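\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\def\w{\wedge}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\V{{\mathcal V}}
\def\B{{\mathcal B}}
\def\I{{\mathcal I}}
\def\mult{{\rm mult}}
\def\1{{\bf 1}}
\def\ep{\epsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{preremark}[thm]{Remark}
\newtheorem{preex}[thm]{Example}
\newenvironment{remark}{\begin{preremark}}{\qed\end{preremark}}
\newenvironment{ex}{\begin{preex}}{\qed\end{preex}}
\numberwithin{equation}{section}

\title[Attenuation of singularities in all bidegrees]
{Segre masses, Lelong numbers, and \\ attenuation of singularities in all bidegrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T$ be a closed positive current of arbitrary bidegree $(p,p)$, $p\ge1$, on a
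projective variety of dimension $n$. We prove that for each $\ep>0$ there is a
blow-up, with multiplicities at most $n!$, on which the strict transform of $T$
has Lelong number less than $\ep$ at every point. The center is defined by forms
of degree $O(\ep^{-1/p})$, and this exponent is optimal. If alterations are
allowed, the model can be chosen toroidal. It follows that $T$ is a finite sum of
currents of integration and birational images of currents with arbitrarily small
Lelong numbers.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective variety of dimension $n$ and let $T$ be a closed
positive current on $X$ of bidimension $(k,k)$, where $k<n$. We call $k$ the
\emph{dimension} of $T$ and put $p=n-k$. The Lelong number $\ell_xT$ extends the
multiplicity of a cycle at $x$, and Siu's theorem, \cite{Siu}, says that its upper level
sets are analytic, just as for cycles. This paper is about the corresponding
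extension of resolution of singularities.

The model case is a psh (plurisubharmonic) function $G=\log|f|+O(1)$ on a manifold, for
instance the Green function with poles along the ideal generated by $f$, with zero set $Z$.
On a log resolution $\pi$ of this ideal, $dd^c\pi^*G=[D]+dd^cB$ with $B$ locally bounded.
Andersson and Wulcan, \cite{AW}, defined the products $(dd^cG)^p$ for all $p$ and showed that
\begin{equation}\label{model}
(dd^cG)^p=\pi_*\big([D]\w(dd^cB)^{p-1}\big)+\pi_*(dd^cB)^p.
\end{equation}
Thus $(dd^cG)^p$ is a finite sum of direct images of currents without Lelong
numbers, living on the modification and on the components of $D$. From \eqref{model}
and \cite{ASWY} they deduced King's formula for $M_p=\1_Z(dd^cG)^p$ and identified the Lelong numbers of $M_p$
with the Segre numbers.

A general current can have positive Lelong numbers on a dense set, so the most one
can ask of a modification is that it makes them small. This is known as
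\emph{attenuation of singularities}. It was established for $(1,1)$-currents on surfaces by
Favre and Jonsson, \cite[Theorem~7.1]{FJ}, in the local case, and by Guedj, \cite{Gue},
in the compact case. In that situation a blow-up never increases the Lelong numbers of the strict transform.
Already in dimension three a modification can increase them by an arbitrary factor, see
Example~\ref{amplify}. In higher bidegree there are further obstacles: there are no local
psh potentials, no multiplier ideals, and in general no pullback. One can replace $T$ by a
$(1,1)$-current with the same Lelong numbers, \cite{Vig}, but this operation does not commute
with strict transforms. We know of no earlier attenuation theorem for $2\le k\le n-2$.

If $\pi\colon Y\to X$ is the blow-up of an ideal with zero set $Z$, the \emph{strict
transform} $T_Y$ is the extension by zero of the pullback of $T$ from $X\setminus Z$, so that
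\begin{equation}\label{split}
T=\pi_*T_Y+\1_ZT.
\end{equation}
Our main theorem gives attenuation in every dimension and bidegree, with an effective bound.

\begin{thm}\label{main}
Let $X\subset\P^M$ be a projective variety of dimension $n$. There is a constant $C_X$
such that the following holds for each closed positive current $T$ on $X$ of dimension
$k=n-p<n$ and each $\ep>0$. There is a space $W$ of forms of degree
\begin{equation}\label{bound}
m\le C_X(1+\deg T/\ep)^{1/p},
\end{equation}
not all vanishing on $X$, such that the blow-up $Y\subset X\times\P(W^*)$ of the ideal generated by $W$ satisfies
\begin{enumerate}
\item[(i)] $\ell_yT_Y<\ep$ for all $y\in Y$,
\item[(ii)] $\mult_yY\le n!$ for all $y\in Y$,
\item[(iii)] $\deg(\1_AT_Y)<\ep(\deg A+\dim A)$ for all subvarieties $A\subset Y$, where
degrees refer to the Segre embedding.
\end{enumerate}
\end{thm}

The exponent in \eqref{bound} cannot be improved, see Example~\ref{sharp}, and (i) and (ii)
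persist on the normalization of $Y$. Part (iii) is of interest since a current of higher
bidegree can concentrate on a subvariety without having any Lelong numbers.
Applying the theorem again to the last term in \eqref{split}, we get a version of
\eqref{model} for arbitrary currents.

\begin{cor}\label{decomp}
Let $T$ be a closed positive current of dimension $k$ on a projective variety $X$ and let $\ep>0$. Then $T$ is a
finite sum
\[
T=\sum_j\beta_j[Z_j]+\sum_i(\pi_i)_*R_i,
\]
where $\beta_j>0$, the $Z_j$ are subvarieties of dimension $k$, each $\pi_i\colon Y_i\to X_i$ is a
blow-up of a subvariety $X_i\subset X$ with multiplicities at most $(\dim X_i)!$, and $R_i$ is a
closed positive current on $Y_i$ all of whose Lelong numbers are less than $\ep$.
\end{cor}

The model $Y$ may be singular. Our next two results address this in different ways.
In the first one the Lelong numbers are measured on projective space.

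\begin{thm}\label{cover}
Let $X$, $T$, and $\ep$ be as in Theorem~\ref{main}. There are a blow-up $Y\to X$ and a
finite morphism $F\colon Y\to\P^n$ such that $\ell_t(F_*T_Y)<\ep$ for all $t\in\P^n$.
\end{thm}

The second one is an analogue for currents of de Jong's theorem, \cite{dJ1,dJ2}. Recall that an
\emph{alteration} is a surjective and generically finite morphism of projective varieties.

\begin{thm}\label{toroidal}
Let $X$ be a projective manifold of dimension $n$, let $Z\subsetneq X$ be Zariski closed,
let $T$ be a closed positive current of dimension $k<n$, and let $\ep>0$. There are an alteration
$\pi\colon Y\to X$ and a dense Zariski open set $U\subset Y\setminus\pi^{-1}(Z)$, on which $\pi$ is a local
biholomorphism, such that
\begin{enumerate}
\item[(i)] $U\subset Y$ is a toroidal embedding, and $Y$ is a local complete intersection with multiplicities at most
$2^{n-1}$,
\item[(ii)] the extension by zero of $\pi^*T|_U$ has Lelong number less than $\ep$ at every point of $Y$.
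\end{enumerate}
\end{thm}

\begin{remark}
When $k=1$, any resolution of the model in Theorem~\ref{main} still satisfies (i), see
Remark~\ref{curves}. In particular we recover the theorem of \cite{Gue} for projective
surfaces. For $k\ge2$ we do not prove that $Y$ can be chosen smooth, and our method does
not apply to non-algebraic $X$.
\end{remark}

The proof of Theorem~\ref{main} is an adaptation of Albanese's method, \cite{Alb}, see
\cite[Section~2.5]{Kol}, in which a variety is projected repeatedly from its most singular
points; this is the origin of the bound $n!$. The new point is that the method applies to
currents and to the variety at the same time. A projection from $y$ costs one section, and it lowers
the degree of $T$ by a \emph{Segre mass}, which is at least $\ell_yT$. There are about $m^n$ sections of degree
$m$, whereas the corresponding degree of $T$ is only of order $m^k$. So we run out of bad points before we run out of sections.
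For Theorem~\ref{toroidal} we follow de Jong's induction over families of curves. Theorem~\ref{main}
is used to find a family whose members meet $T$ with small local intersection numbers, and we show that this
property survives any alteration of the base.

\smallskip
Section~\ref{lelong} collects the facts about Lelong numbers that we rely on, and
Section~\ref{segre} introduces the Segre masses. Theorem~\ref{main} and Corollary~\ref{decomp} are
proved in Section~\ref{proofmain}, and Theorem~\ref{cover} in Section~\ref{generic}.
Section~\ref{families} contains two estimates for currents in families, which lead to Theorem~\ref{toroidal} in
Section~\ref{prooftor}.

\section{Lelong numbers}\label{lelong}

From now on all currents called $T$, $R$, or $S$ are closed and positive, and varieties are irreducible.
We normalize $d^c$ so that $dd^c\log|z|=[0]$ in $\C$, and write $\beta_x=dd^c|x|^2/2$. If $f$ is a
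tuple of forms of the same degree on $\P^N$, then $\omega_f=dd^c\log|f|$ outside the zero set of $f$.
The Fubini-Study form is denoted by $\omega$.

A current on a variety $X\subset\P^N$ is a current $T$ on $\P^N$ with support in $X$; over
$X_{reg}$ this is the usual notion. If $T$ has dimension $k$, then $\deg T=\int T\w\omega^k$. By the
Skoda-El~Mir theorem, a current of finite mass outside an analytic set $A$ extends by zero to a
closed positive current. In particular $\1_AT$ is closed. For this, and for everything recalled below, see
\cite[Chapter~III]{Dem}.

A \emph{weight} at $x$ is a continuous psh function $\varphi$ with values in $[-\infty,\infty)$, such that
$\varphi(x)=-\infty$ and $\varphi$ is finite at the nearby points of the support of $T$. The generalized Lelong
number $\ell_x(T,\varphi)$ is the mass of $T\w(dd^c\varphi)^k$ at $x$. If $w$ are coordinates centered at $x$, then
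$\ell_xT=\ell_x(T,\log|w|)$ does not depend on $w$, and it is the decreasing limit of
\begin{equation}\label{density}
r^{-2k}\int_{|w|<r}T\w\beta_w^k
\end{equation}
as $r\to0$. We have $\ell_x[X]=\mult_xX$. We need three properties, due to Demailly, \cite{Dem87}.

\smallskip
\noindent(L1) If $\psi\ge c\varphi-O(1)$ on the support of $T$, where $c>0$, then
$\ell_x(T,\psi)\le c^k\ell_x(T,\varphi)$.

\smallskip
\noindent(L2) If $F$ is a germ of a holomorphic map at $x$ that is finite on the support of $T$, then
$\ell_{F(x)}(F_*T,\varphi)=\ell_x(T,\varphi\circ F)$.

\smallskip
\noindent(L3) Let $\varphi_\alpha(w)$ be weights with a single pole $x(\alpha)$. If $\varphi_\alpha(w)$ is continuous and
psh in $(w,\alpha)$, and $e^{\varphi_\alpha(w)}$ is locally H\"older continuous in $\alpha$, then the sets
$\{\alpha;\ \ell_{x(\alpha)}(T,\varphi_\alpha)\ge c\}$ are analytic.

\smallskip
Let $u(t,z)$ be psh near the origin in $\C^d\times\C$. For $\nu>0$, Kiselman's directional Lelong number, \cite{Kis}, is
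\begin{equation}\label{kappa}
\kappa_u(\nu)=\lim_{r\to0}\frac{\sup\{u(t,z);\ |t_j|\le r^\nu,\ |z|\le r\}}{\log r}
=\ell_0\big(dd^cu,\log(|t|+|z|^\nu)\big).
\end{equation}
The limit is the same if the supremum is replaced by the mean value over the distinguished boundary.
Hence we may also take the mean value in $z$ and the supremum in $t$, over a polydisc or a ball. Clearly
$\kappa_u(\nu)$ increases with $\nu$ and is at most the Lelong number of $u(0,\cdot)$ at $0$.

\section{Strict transforms and Segre masses}\label{segre}

Let $S$ be a current of dimension $k$ on $\P^N$, and let $\sigma$ be a nonzero tuple of linear forms with zero set
$\Lambda$. We define the \emph{Segre mass}
\[
s(S,\sigma)=\deg S-\int_{\P^N\setminus\Lambda}S\w\omega_\sigma^k.
\]
For $\sigma=0$ we let $s(S,\sigma)=\deg S$.

\begin{remark}
Assume that $S=[Y]$, where $Y$ is a manifold of dimension $n$ not contained in $\Lambda$, and let $M_j$ be the currents
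of \cite{AW} associated with $\log|\sigma|$ on $Y$. Their recursive definition and Stokes' theorem give
$s([Y],\sigma)=\sum_j\int M_j\w\omega^{n-j}$, cf.\ the mass formula in \cite{ABW}. This explains the name. For a general $S$
the currents $M_j$ need not be defined, but this total mass still is.
\end{remark}

\begin{lma}\label{loss}
We have $s(S,\sigma)\ge\deg\1_\Lambda S$, and $s(S,\sigma)\ge\ell_yS$ for each $y\in\Lambda$.
\end{lma}

\begin{proof}
Assume first that $\sigma\neq0$. The smooth forms $dd^c\log(|\sigma|^2+\delta|z|^2)^{1/2}$ are cohomologous to $\omega$ and tend to
$\omega_\sigma$ outside $\Lambda$ as $\delta\to0$. By Fatou's lemma, applied to $S'=\1_{\P^N\setminus\Lambda}S$, the
integral of $S'\w\omega_\sigma^k$ is at most $\deg S'$. This is the first inequality.

Let $z'$ be a basis for the linear forms that vanish at $y$, and let
$\omega_\delta=dd^c\log(|\sigma|^2+\delta|z'|^2)^{1/2}$. The measure $S\w\omega_\delta^k$ has total mass $\deg S$, and by (L1)
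its mass at $y$ is $\ell_yS$. Outside $\Lambda$ we have $\omega_\delta\to\omega_\sigma$, so the second inequality also follows from
Fatou's lemma. The same measure shows that $\ell_yS\le\deg S$, which covers the case $\sigma=0$.
\end{proof}

Let $W\ne0$ be a space of forms of degree $m$ on $\P^M$, identified with a basis, and let $Z_W$ be its zero set. The graph of
$W$ is an embedding of $\P^M\setminus Z_W$ in $\P^M\times\P(W^*)$, which we regard as a subvariety of $\P^N$ by the Segre embedding.
If $T$ is a current of dimension $k$ on $\P^M$, its image under the graph has mass
\begin{equation}\label{finite}
\int_{\P^M\setminus Z_W}T\w(\omega+\omega_W)^k\le(m+1)^k\deg T;
\end{equation}
to see this, approximate $\omega_W$ by $dd^c\log(|W|^2+\delta|z|^{2m})^{1/2}$. So the image extends by zero to a current
$T_W$ on $\P^N$. Its degree is the left hand side of \eqref{finite}, and it does not depend on the basis. For $W=0$ we put $T_W=0$.

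Let $W'$ be a subspace of $W$. The products $z_ig$ with $g\in W'$ are linear forms on $\P^N$; denote by
$\sigma(W')$ the tuple obtained when $g$ runs through a basis. On the graph we have $\omega_{\sigma(W')}=\omega+\omega_{W'}$ outside $Z_{W'}$. Since $T_W$ has
no mass above $Z_W$, it follows that
\begin{equation}\label{drop}
\deg T_W-\deg T_{W'}=s\big(T_W,\sigma(W')\big).
\end{equation}

We also need strict transforms under an alteration $\pi\colon Y\to X$ of a projective manifold. Let $U\subset Y$ be a Zariski open
set on which $\pi$ is a local biholomorphism. By \cite[Theorem~1.1]{DS1}, a current $T$ on $X$ is dominated by a weak limit
of smooth closed positive forms of bounded mass. The pullbacks of these forms have bounded mass for cohomological reasons.
Hence $\pi^*T|_U$ has finite mass and extends by zero to $Y$, cf.\ \cite[Section~5]{DS2}. We call this extension the
\emph{strict transform from $U$}.

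\section{Proof of Theorem~\ref{main}}\label{proofmain}

Let $V$ be a space of forms of degree $m$ that maps isomorphically onto the degree $m$ part of the homogeneous coordinate
ring of $X$. For a subspace $W\subset V$ let
\[
\Phi(W)=\frac{\deg T_W}{\ep}+\frac{\deg[X]_W}{n!+1}.
\]
In view of \eqref{finite},
\[
\Phi(V)\le\frac{(m+1)^k\deg T}{\ep}+\frac{(m+1)^n\deg X}{n!+1}.
\]
On the other hand $\dim V=m^n\deg X/n!+O(m^{n-1})$. Thus there are $c>0$ and $m_0$, depending only on $X$, such that
\[
\dim V-\Phi(V)\ge c(m+1)^n-(m+1)^k\deg T/\ep,\qquad m\ge m_0.
\]
We can therefore choose $m$ satisfying \eqref{bound} so that $\dim V>\Phi(V)$.

Among all subspaces $W\subset V$ with $\dim W>\Phi(W)$, take one of minimal dimension. Since $\Phi(0)=0$ we have $W\neq0$, and so $W$
does not vanish on $X$. The closure $Y$ of the graph of $W$ over $X\setminus Z_W$ is the blow-up of the ideal generated by $W$, and
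$[X]_W=[Y]$ and $T_W=T_Y$. If $W'\subsetneq W$, then $\dim W'\le\Phi(W')$ by minimality, and hence
$\Phi(W)-\Phi(W')<\dim W/W'$. By \eqref{drop} this means that
\begin{equation}\label{stable}
\frac{s(T_Y,\sigma(W'))}{\ep}+\frac{s([Y],\sigma(W'))}{n!+1}<\dim W/W',\qquad W'\subsetneq W.
\end{equation}

Given $y\in Y$, let $W'\subset W$ be the hyperplane of linear forms on $\P(W^*)$ that vanish at the image of $y$. Then $\sigma(W')$ vanishes at $y$, and
Lemma~\ref{loss} and \eqref{stable} give
\[
\frac{\ell_yT_Y}{\ep}+\frac{\mult_yY}{n!+1}<1.
\]
This proves (i) and (ii).

Given a subvariety $A\subset Y$, let $W'$ consist of the forms that vanish on the image of $A$ in $\P(W^*)$. Multiplication by a coordinate $z_i$ that does not vanish
identically on $A$ embeds $W/W'$ in the space of restrictions to $A$ of linear forms on $\P^N$. This space has dimension at most
$\deg A+\dim A$, by the classical lower bound for the degree of a variety in its linear span. Now (iii) follows from
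Lemma~\ref{loss} and \eqref{stable}, and Theorem~\ref{main} is proved.

\begin{proof}[Proof of Corollary~\ref{decomp}]
We use induction on $n=\dim X$. If $n<k$, then $T=0$, and if $n=k$, then $T$ is a multiple of $[X]$, see
\cite[Chapter~III.2]{Dem}. If $n>k$, apply Theorem~\ref{main} and \eqref{split}. By successive restrictions, $\1_ZT$ is a finite sum of
closed positive currents on the irreducible components of $Z$, and these have dimension less than $n$.
\end{proof}

\begin{ex}\label{sharp}
Let $X=\P^n$ and $f=(z_1^d-z_0^d,\ldots,z_n^d-z_0^d)$. The current $T=d^{-p}(dd^c\log|f|)^p$ has degree $1$, and its Lelong number at each
of the $d^n$ zeros of $f$ is $d^{-p}$. No nonzero form of degree less than $d$ vanishes at all these points. So if $m<d$, then
$Z_W$ misses one of them, and $T_Y$ has Lelong number $d^{-p}$ there. For $\ep=d^{-p}$ we thus need $m\ge\ep^{-1/p}$.
\end{ex}

\begin{remark}\label{curves}
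Let $g\colon\widetilde Y\to Y$ be a projective birational morphism, and let $\widetilde T$ be the strict transform of $T_Y$ from the set where $g$ is an isomorphism.
If $g$ is the normalization, then $\ell_{\tilde y}\widetilde T\le\ell_{g(\tilde y)}T_Y$ by (L1) and (L2). The same holds for $[Y]$, so (i) and (ii) hold on $\widetilde Y$.

If $k=1$, the inequality is true for any $g$. Indeed, embed $\widetilde Y$ in $Y\times\P^l$, and let $\sigma$ consist of the products of the coordinates
on $\P^l$ and the linear forms that vanish at $y=g(\tilde y)$. Since $k=1$ and $\widetilde T$ has no mass on $g^{-1}(y)$, the contributions from $\P^l$ cancel in the definition of $s(\widetilde T,\sigma)$.
Thus $s(\widetilde T,\sigma)=\ell_y(g_*\widetilde T)\le\ell_yT_Y$, and Lemma~\ref{loss} applies. For $k=1$ we therefore get attenuation on a smooth model.
\end{remark}

When $k\ge2$ one cannot simply pass to an arbitrary resolution.

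\begin{ex}\label{amplify}
In $\C^3$ the Lelong numbers of $T=d^{-1}[z=(y-x)^d]$ are at most $1/d$. The map $(x,y',z')\mapsto(x,xy',x^{2d}z')$ is a chart of a composition of blow-ups with smooth centers.
The strict transform of $T$ is $d^{-1}[x^dz'=(y'-1)^d]$, which has Lelong number $1$ along a line.
\end{ex}

\section{Generic projections}\label{generic}

Let $Y\subset\P^N$ be a variety of dimension $n$ and let $R$ be a current on $Y$ of dimension $k<n$. Let $\V$ be the space of forms of degree
$e=n+1$ on $\P^N$. If $f\in\V^l$ vanishes at $y$, and $w$ are affine coordinates, we put
\[
\lambda_\nu(y,f)=\ell_y\big(R,\log(|f|+|w-y|^\nu)\big),\qquad\nu=1,2,\ldots.
\]
By (L1) this number does not depend on the coordinates and is invariant under the action of $GL_l$ on $f$. If $F\in\V^{l+1}$ and $t\in\P^l$ is a line in $\C^{l+1}$, let
$F_t\in\V^l$ be the image of $F$ in $\V\otimes(\C^{l+1}/t)$, which is well-defined up to $GL_l$. Thus $\{F_t=0\}$ is the fiber over $t$ of the rational map defined by $F$, together with the base locus.
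``Very general'' means outside a countable union of proper Zariski closed sets.

\begin{lma}\label{tangency}
Assume that $\ell_yR<\ep$ for all $y$, and that either $l=n$ or $l=k=n-1\ge1$. Let $F\in\V^{l+1}$ be very general. Then for all $y\in Y$ and $t\in\P^l$ with
$F_t(y)=0$, the set $Y\cap\{F_t=0\}$ has dimension $n-l$ at $y$, and
\[
\lambda_\nu(y,F_t)<e^k\ep,\qquad\nu=1,2,\ldots.
\]
\end{lma}

\begin{proof}
The pairs $(y,f)\in\P^N\times\V^l$ with $f(y)=0$ form a vector bundle $\I$ over $\P^N$. Let $\B_0\subset\I$ be the set where $y\in Y$ and
$\dim_y(Y\cap\{f=0\})>n-l$, and for $\nu\ge1$ let $\B_\nu$ be the set where $\lambda_\nu\ge e^k\ep$. These sets are analytic, by the semicontinuity of fiber dimension and by (L3).
They are invariant under scaling of $f$, and hence algebraic by Chow's theorem.

We claim that for $y\in Y$ the cone $\B_{\nu,y}$ has codimension at least $e$ in $\I_y$. Choose affine coordinates $w$ centered at $y$ such that
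$w'=(w_1,\ldots,w_n)$ satisfies $|w'|\sim|w|$ on $Y$ near $y$, and let $x=(w_1,\ldots,w_l)$. We can arrange that
\begin{equation}\label{goodx}
\ell_y\big(R,\log(|x|+|w|^\nu)\big)<\ep,\qquad\nu\ge1.
\end{equation}
If $l=n$ this is immediate from (L1). If $l=k=n-1$, then the direct image of the germ of $R$ under $w'$ has bidegree $(1,1)$, so it equals $dd^cu$ for some psh $u$.
By (L1) and (L2), the Lelong number of $u$ at $0$ is $\ell_yR$. A psh function has the same Lelong number as its restriction to a generic line, \cite{Siu}, and after a
linear change of $w'$ we may assume that the $w_n$-axis is such a line. The left hand side of \eqref{goodx} is $\kappa_u(\nu)$, by (L1), (L2), and \eqref{kappa}. It is therefore at most $\ell_yR$.

Now consider the tuples
\[
f=\big(g(w_1),\ldots,g(w_l)\big),
\]
where $g$ is a polynomial in one variable of degree at most $e$ with $g(0)=0$. They form a linear subspace of $\I_y$ of dimension $e$. If $g\neq0$, then $|f|\ge c|x|^e$
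near $y$ for some $c>0$. Hence $Y\cap\{f=0\}$ has dimension $n-l$ at $y$, and $\lambda_\nu(y,f)<e^k\ep$ by (L1) and \eqref{goodx}. So the subspace meets the cone
$\B_{\nu,y}$ at most in the origin, which proves the claim.

For fixed $(y,t)$ the map $F\mapsto F_t$ is linear and surjective. The condition $(y,F_t)\in\B_\nu$ thus has codimension at least $l+e$ in $\V^{l+1}$. Since
$\dim(Y\times\P^l)=n+l<l+e$, the tuples $F$ that satisfy it for some $(y,t)$ lie in a proper Zariski closed set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cover}]
Apply Theorem~\ref{main} with $\ep'=\ep/(ne^k)$, let $R=T_Y$, and take a very general $F\in\V^{n+1}$. It has no zeros on $Y$ and defines a finite morphism to $\P^n$. By (L1) and (L2),
\[
\ell_t(F_*R)=\sum_{y\in F^{-1}(t)}\ell_y(R,\log|F_t|).
\]
By the \L ojasiewicz inequality each term equals $\lambda_\nu(y,F_t)$ for large $\nu$. So it is less than $e^k\ep'$ by Lemma~\ref{tangency}, and it vanishes unless $\ell_yR>0$.

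By Siu's theorem the set where $\ell_yR>0$ is a countable union of subvarieties of dimension at most $k\le n-1$. The forms in $\V$ take independent values at any $n+1$ distinct points. Hence the
condition that $F_t$ vanishes at $n+1$ given points has codimension $n(n+1)$. These points and $t$ vary in countably many families of dimension at most $(n+1)(n-1)+n<n(n+1)$.
It follows that at most $n$ terms in the sum are nonzero.
\end{proof}

The case $l=n-1$ of the lemma gives the family of curves that we need for Theorem~\ref{toroidal}.

\begin{prop}\label{fibration}
Let $T$ be a current of dimension $n-1$ on a projective manifold $X$ of dimension $n\ge2$, and let $a>0$. There are a birational morphism $\Gamma\to X$, a strict transform $T_\Gamma$ of $T$, and a morphism
$\Gamma\to\P^{n-1}$ with one-dimensional fibers, with the following property. For each $\xi\in\Gamma$ there is a finite germ
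\[
(t,z)\colon(\Gamma,\xi)\to(\C^{n-1}\times\C,0),
\]
where $t$ is the map to $\P^{n-1}$ in local coordinates, and a psh function $u$, such that $(t,z)_*T_\Gamma\le dd^cu$ and $\kappa_u(\nu)\le a$ for all $\nu$.
\end{prop}

\begin{proof}
Apply Theorem~\ref{main} with $\ep=a/e^{n-1}$, let $R=T_Y$, and take $F=(F_1,\ldots,F_n)$ as in Lemma~\ref{tangency}. By Bertini's theorem we may assume that $F$ has finitely many zeros on $Y$, and that they are
regular points at which the $F_j$ are local coordinates. Let $\Gamma$ be the blow-up of $Y$ at these points, that is, the closure of the graph of $F$. Its fibers over $\P^{n-1}$ are curves by the lemma.

Let $\xi=(y,t_0)$. After a linear change we have $t_0=[0:\cdots:0:1]$ and $t=f/F_n$, where $f=(F_1,\ldots,F_{n-1})$. Since $\kappa_u$ is increasing, it suffices to consider integers $\nu$.

Assume that $F_n(y)\neq0$. Then $\Gamma=Y$ near $\xi$ and $|t|\sim|f|$. Choose $z$ so that $(t,z)$ is finite, and write $(t,z)_*R=dd^cu$. By the \L ojasiewicz inequality, $|t|+|z|^\nu\ge c(|f|+|w-y|^{\nu'})$ on $Y$ near $y$,
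for some $c>0$ and $\nu'$. So $\kappa_u(\nu)\le\lambda_{\nu'}(y,f)<a$ by (L1), (L2), and \eqref{kappa}.

If $F_n(y)=0$, let $z=F_n$. Then $(f,z)$ are coordinates on $Y$ and $(t,z)$ are coordinates on $\Gamma$. Write $R=dd^cu_0$ and let $u(t,z)=u_0(tz,z)$. Then $T_\Gamma\le dd^cu$. Taking mean values over tori in
\eqref{kappa}, we get $\kappa_u(\nu)=\kappa_{u_0}(\nu+1)=\lambda_{\nu+1}(y,f)<a$.
\end{proof}

\section{Lelong numbers in families}\label{families}

Let $S$ be a current of dimension $k$ on $\P^m\times\P^M$, let $q$ be the projection onto $\P^m$, and let $\theta$ be the Fubini-Study form on $\P^M$. Then
\begin{equation}\label{vertical}
S_j=q_*(S\w\theta^j),\qquad 0\le j\le k,
\end{equation}
is a current of dimension $k-j$ on $\P^m$. Fix a point $y$ and let $b=q(y)$. After unitary changes of coordinates we have standard affine coordinates $(x,\zeta)$ centered at $y$. Let
\[
A(r,s)=r^{-2k}\int_{|x|<r,\ |\zeta|<s}S\w\beta_x^k,\qquad
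h(S,y)=\limsup_{\gamma\to0^+}\,\limsup_{r\to0}A(r,r^\gamma).
\]
By \eqref{density},
\begin{equation}\label{trivial}
h(S,y)\le\ell_bS_0.
\end{equation}

\begin{prop}\label{fibered}
There is a constant $C_k$, depending only on $k$, such that
\[
\ell_yS\le h(S,y)+C_k\sum_{j=1}^k\ell_bS_j.
\]
\end{prop}

\begin{proof}
The forms $\alpha_r=dd^c\log(r^2+|x|^2)^{1/2}$ and $\theta_s=dd^c\log(s^2+|\zeta|^2)^{1/2}$ extend to K\"ahler forms on $\P^m$ and $\P^M$, whose classes do not depend on $r$ and $s$; moreover $\theta_1=\theta$.
We have $r^{-2}\beta_x\le4\alpha_r$ where $|x|<r$, and $s^{-2}\beta_\zeta\le4\theta_s$ where $|\zeta|<s$. Using \eqref{density} with radius $1$ in the coordinates $(x/r,\zeta/s)$, we get
\begin{equation}\label{box}
\ell_yS\le A(r,s)+4^k\sum_{j=1}^k\binom kj\int_{|x|<r}S\w\alpha_r^{k-j}\w\theta_s^j.
\end{equation}

Let $s=r^\gamma$ and
\[
g=\frac{1}{\log(1/r)}\log\frac{r+|x|^2}{r^2+|x|^2}.
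\]
This function is smooth on $\P^m$, and $0\le g\le1$. For small $r$ we have $g\ge1/2$ where $|x|<r$, and $g\to0$ uniformly outside any neighborhood of $b$. Furthermore
\[
dd^cg=\frac{2(\alpha_{\sqrt r}-\alpha_r)}{\log(1/r)},\qquad\theta_s-\theta=dd^c\phi,
\]
where $\phi$ is smooth and $|\phi|\le\gamma\log(1/r)$. By Stokes' theorem,
\[
\int gS\w\alpha_r^{k-j}\w(\theta_s^j-\theta^j)
=\sum_{i=0}^{j-1}\int\phi\,dd^cg\w S\w\alpha_r^{k-j}\w\theta_s^i\w\theta^{j-1-i}.
\]
The right hand side is at most $4j\gamma\int S\w\alpha_1^{k-j+1}\w\theta^{j-1}$, since the total masses involved only depend on cohomology classes.

As $r\to0$, the measures $S_j\w\alpha_r^{k-j}$ converge weakly to $S_j\w(dd^c\log|x|)^{k-j}$, see \cite[Chapter~III.4]{Dem}. Hence
\[
\limsup_{r\to0}\int gS\w\alpha_r^{k-j}\w\theta^j=\limsup_{r\to0}\int gS_j\w\alpha_r^{k-j}\le\ell_bS_j.
\]
So the upper limit of the $j$th integral in \eqref{box} is at most $2\ell_bS_j+O(\gamma)$. It remains to let $\gamma\to0$.
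\end{proof}

If $S$ lives over a base of dimension $k$, then $S_0$ has bidegree $(0,0)$ there, and \eqref{trivial} is of no use. In that case we rely on the next lemma. Its proof uses exponential integrability in the same way as the results of Favre and
Kiselman on pullbacks of psh functions, \cite{Fav,Kis2}. It is essential that the bound does not depend on the map $\tau$.

\begin{lma}\label{basechange}
Let $\tau\colon B\to\P^d$ be an alteration, let $b\in B\subset\P^m$, and let $x$ and $t$ be coordinates centered at $b$ and $\tau(b)$. Let $u(t,z)$ be psh near $0\in\C^d\times\C$, with $\kappa_u(\nu)\le a$ for all $\nu$, and
let $\mu_t$ be the measure $dd^cu(t,\cdot)$. Then
\[
\limsup_{\gamma\to0^+}\,\limsup_{r\to0}\ r^{-2d}\int_{B\cap\{|x|<r\}}\mu_{\tau(x)}\big(\{|z|<r^\gamma\}\big)\,\beta_x^d\le a\,\mult_bB.
\]
\end{lma}

\begin{proof}
Let $\sigma_r$ be the probability measure on $B\cap\{|x|<r\}$ that is proportional to $\beta_x^d$. Since $r^{-2d}$ times the normalizing constant decreases to $\mult_bB$, it is enough to bound the integrals with respect to $\sigma_r$ by $a$.
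We may assume that $u$ is negative near the closed unit polydisc, because the effect of rescaling $z$ is absorbed by halving $\gamma$.

Fix $\gamma$, let $L=\log(1/r)$, and let $v(t)$ be the mean value of $u(t,\cdot)$ over the circle $|z|=r^\gamma$. Then $v$ is psh, and by Jensen's formula
\begin{equation}\label{jensen}
\gamma L\,\mu_t\big(\{|z|<r^\gamma\}\big)\le-v(t)
\end{equation}
for almost all $t$. The function $M(\rho)=\sup_{|t|\le\rho}v$ is convex in $\log\rho$. By \eqref{kappa}, for fixed $\lambda>0$,
\begin{equation}\label{asymp}
M(r^\lambda)=-\big(\kappa_u(\lambda/\gamma)+o(1)\big)\gamma L,\qquad r\to0.
\end{equation}
Let $\eta=\kappa_u(3/(4\gamma))-\kappa_u(1/(2\gamma))+\gamma$. Then $\eta>0$, and $\eta\to0$ as $\gamma\to0$ since $\kappa_u$ is increasing and bounded. Put $\rho=r^{3/4}$. By convexity and \eqref{asymp}, for small $r$,
\[
M(\rho)-M(\rho/2)\le\frac{M(r^{1/2})-M(\rho)}{L/4}\le4\gamma\eta.
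\]
Thus $\psi=(v-M(\rho))/(4\gamma\eta)$ is nonpositive for $|t|\le\rho$, and its supremum over $|t|\le\rho/2$ is at least $-1$. By the uniform exponential integrability of such functions, see \cite[Theorem~4.4.5]{Hor}, there are
$c,C>0$ depending only on $d$ such that
\begin{equation}\label{skoda}
\int_{|t|<\rho/2}e^{-c\psi}dV\le C\rho^{2d}\le C.
\end{equation}

The direct image under $\tau$ of the volume measure of $B$ has a density in $L^{1+\delta}$ for some $\delta>0$. Indeed, the generic fibers of $\tau$ have bounded cardinality, and if $J$ is the Jacobian of $\tau$ on a resolution of $B$, then
$|J|^{-2\delta}$ is integrable for small $\delta$. For small $r$ the support of $\sigma_r$ is mapped into $\{|t|<\rho/2\}$. Hence \eqref{skoda} and H\"older's inequality give
\[
\int e^{-c'\psi\circ\tau}d\sigma_r\le C'r^{-2d},
\]
where $c',C'>0$ do not depend on $r$ or $\gamma$. By Jensen's inequality, $-\int\psi\circ\tau\,d\sigma_r\le C''L$. Together with \eqref{asymp} this yields
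\[
-\int v\circ\tau\,d\sigma_r\le-M(\rho)+4C''\gamma\eta L\le\big(a+4C''\eta+o(1)\big)\gamma L.
\]
The lemma now follows from \eqref{jensen}, letting first $r\to0$ and then $\gamma\to0$.
\end{proof}

\section{Proof of Theorem~\ref{toroidal}}\label{prooftor}

By a \emph{nodal family} we mean a flat projective family of connected curves with at most ordinary double points, together with finitely many disjoint sections in the smooth locus. We define a \emph{nodal tower} $(Y,U)$ of dimension
$n$ recursively. For $n=0$, $Y=U$ is a point. For $n\ge1$, $Y$ is a nodal family over a nodal tower $(B,U_B)$ of dimension $n-1$, it is smooth over $U_B$, and $U$ is the complement of the sections in $Y|_{U_B}$.

Locally $Y$ is either $B\times\C$ or $\{\zeta_1\zeta_2=g\}\subset B\times\C^2$, where $g$ is a function on $B$ without zeros in $U_B$. It follows by induction that $Y$ is a local complete intersection and that $U\subset Y$ is toroidal, cf.\ \cite{AdJ}.
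At a node, $\zeta_1+\zeta_2$ makes $Y$ finite and flat of degree two over $B\times\C$. So the multiplicity is at most doubled in each step, and it is at most $2^{n-1}$. Thus a nodal tower satisfies (i).

We use semistable reduction in the following form, see \cite{dJ1}, \cite[Theorem~2.4]{dJ2}, and \cite{Tem}.

\smallskip
\noindent(SR) \emph{Let $\Gamma\to P$ be a surjective morphism of projective varieties of relative dimension one, and let $U_\Gamma\subset\Gamma_{reg}$ be a dense Zariski open set. There are an alteration $B_1\to P$ with $B_1$ smooth, a nodal family
$C\to B_1$, a morphism $C\to\Gamma$ over $P$, and a dense Zariski open set $U_1\subset B_1$ with the following properties. The set $U_1$ is \'etale over $P$, the family is smooth over $U_1$, and the complement $U_C$ of the sections in $C|_{U_1}$ maps
isomorphically onto an open subset of $U_\Gamma\times_PU_1$.}

\smallskip
\noindent To obtain it in exactly this form, normalize a component of the geometric generic fiber and mark the points outside $U_\Gamma$. This is a stable map to $\Gamma$. It extends over an alteration of $P$ because the moduli stack of stable maps is proper, cf.\ \cite{AO}.

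\smallskip
We prove by induction on $n$ that, given currents $T^0,\ldots,T^{n-1}$ on $X$, where $T^k$ has dimension $k$, there is a nodal tower $(Y,U)$ that satisfies Theorem~\ref{toroidal} for all of them. Since currents of the same dimension can be added,
this gives the same statement for any finite number of currents of dimension less than $n$.

If $n=1$, take $Y=X$ and let $U$ be the complement of $Z$ and of the finitely many atoms of $T^0$ of mass at least $\ep$.

Let $n\ge2$. Put $a=2^{-n}\ep$, and choose $\eta>0$ such that $(1+kC_k)\eta<\ep/2$ for $0\le k<n$. Let $\Gamma\to\P^{n-1}$ be given by Proposition~\ref{fibration} for $T^{n-1}$ and $a$. Choose a dense Zariski open set $U_\Gamma$ that is mapped isomorphically into
$X\setminus Z$ and on which $T_\Gamma$ coincides with $T^{n-1}$, and apply (SR). Then $C\to X$ is an alteration and a local biholomorphism on $U_C$. Let $T^k_C$ be the strict transform of $T^k$ from $U_C$. Embed $C$ in $B_1\times\P^M$, and let $R^k_j$ be the direct image on $B_1$ of $T^k_C\w\theta^j$.

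We apply the induction hypothesis to the manifold $B_1$, the set $B_1\setminus U_1$, the number $\eta$, and all the currents $R^k_j$ with $0\le k-j<n-1$. This gives a nodal tower $(B,U_B)$ and an alteration $B\to B_1$. Let
\[
Y=C\times_{B_1}B\subset B\times\P^M,\qquad U=U_C\times_{B_1}U_B.
\]
Then $(Y,U)$ is a nodal tower, $\pi\colon Y\to X$ is an alteration, and $\pi$ maps $U$ locally biholomorphically into $X\setminus Z$.

Fix $k$, let $S$ be the strict transform of $T^k$ from $U$, and let $y\in Y$ be a point above $b\in B\subset\P^m$. The currents $S_j$ in \eqref{vertical} have no mass outside $U_B$. On $U_B$ they are the pullbacks of the $R^k_j$, since $B\to B_1$ is a local biholomorphism there.
Hence
\begin{equation}\label{small}
\ell_bS_j<\eta\qquad\text{if }k-j<n-1.
\end{equation}
If $k<n-1$, then Proposition~\ref{fibered}, \eqref{trivial}, and \eqref{small} show that $\ell_yS\le(1+kC_k)\eta<\ep$.

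It remains to estimate $h(S,y)$ when $k=n-1$. Let $\xi$ be the image of $y$ in $\Gamma$, let $(t,z)$ and $u$ be as in Proposition~\ref{fibration}, and let $\tau$ be the alteration $B\to\P^{n-1}$. The pullback of $z$ to $Y$ is holomorphic and vanishes at $y$. So there is a constant $K$ such that $|z|<Ks$ on
$Y\cap\{|x|<r,\ |\zeta|<s\}$ for small $r\le s$.

The measure $S\w\beta_x^k$ is carried by $U$. Near each point of $U_B$ the map $\tau$ is biholomorphic, and the part of $U$ above such a neighborhood is mapped biholomorphically onto an open subset of $U_\Gamma$, in such a way that $S$ corresponds to $T_\Gamma$.
Since $(t,z)_*T_\Gamma\le dd^cu$, Fubini's theorem gives
\[
A(r,s)\le r^{-2k}\int_{B\cap\{|x|<r\}}\mu_{\tau(x)}\big(\{|z|<Ks\}\big)\,\beta_x^k.
\]
As $Kr^\gamma\le r^{\gamma/2}$ for small $r$, Lemma~\ref{basechange} shows that
\[
h(S,y)\le a\,\mult_bB\le2^{n-2}a=\ep/4.
\]
By Proposition~\ref{fibered} and \eqref{small} we conclude that $\ell_yS\le\ep/4+kC_k\eta<\ep$. This completes the induction and the proof of Theorem~\ref{toroidal}.

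\begin{thebibliography}{99}

\bibitem{AdJ} {\sc D.\ Abramovich, A.\ J.\ de Jong}, {\it Smoothness, semistability, and toroidal geometry}, J.\ Algebraic Geom.\ {\bf 6} (1997), 789--801.

\bibitem{AO} {\sc D.\ Abramovich, F.\ Oort}, {\it Alterations and resolution of singularities}, in Resolution of singularities (Obergurgl, 1997), Progr.\ Math.\ {\bf 181}, Birkh\"auser, 2000, 39--108.

\bibitem{Alb} {\sc G.\ Albanese}, {\it Trasformazione birazionale di una superficie algebrica qualunque in un'altra priva di punti multipli}, Rend.\ Circ.\ Mat.\ Palermo {\bf 48} (1924), 321--332.

\bibitem{ABW} {\sc M.\ Andersson, Z.\ B\l ocki, E.\ Wulcan}, {\it On a Monge-Amp\`ere operator for plurisubharmonic functions with analytic singularities}, Indiana Univ.\ Math.\ J.\ {\bf 68} (2019), 1217--1231.

\bibitem{ASWY} {\sc M.\ Andersson, H.\ Samuelsson Kalm, E.\ Wulcan, A.\ Yger}, {\it Segre numbers, a generalized King formula, and local intersections}, J.\ Reine Angew.\ Math.\ {\bf 728} (2017), 105--136.

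\bibitem{AW} {\sc M.\ Andersson, E.\ Wulcan}, {\it Green functions, Segre numbers, and King's formula}, Ann.\ Inst.\ Fourier {\bf 64} (2014), 2639--2657.

\bibitem{Dem87} {\sc J.-P.\ Demailly}, {\it Nombres de Lelong g\'en\'eralis\'es, th\'eor\`emes d'int\'egralit\'e et d'analyticit\'e}, Acta Math.\ {\bf 159} (1987), 153--169.

\bibitem{Dem} {\sc J.-P.\ Demailly}, {\it Complex analytic and differential geometry}, online book, Grenoble, 2012.

\bibitem{DS1} {\sc T.-C.\ Dinh, N.\ Sibony}, {\it Regularization of currents and entropy}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ {\bf 37} (2004), 959--971.

\bibitem{DS2} {\sc T.-C.\ Dinh, N.\ Sibony}, {\it Pull-back of currents by holomorphic maps}, Manuscripta Math.\ {\bf 123} (2007), 357--371.

\bibitem{Fav} {\sc C.\ Favre}, {\it Note on pull-back and Lelong number of currents}, Bull.\ Soc.\ Math.\ France {\bf 127} (1999), 445--458.

\bibitem{FJ} {\sc C.\ Favre, M.\ Jonsson}, {\it Valuative analysis of planar plurisubharmonic functions}, Invent.\ Math.\ {\bf 162} (2005), 271--311.

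\bibitem{Gue} {\sc V.\ Guedj}, {\it Desingularization of quasiplurisubharmonic functions}, Internat.\ J.\ Math.\ {\bf 16} (2005), 555--560.

\bibitem{Hor} {\sc L.\ H\"ormander}, {\it An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.

\bibitem{dJ1} {\sc A.\ J.\ de Jong}, {\it Smoothness, semi-stability and alterations}, Publ.\ Math.\ Inst.\ Hautes \'Etudes Sci.\ {\bf 83} (1996), 51--93.

\bibitem{dJ2} {\sc A.\ J.\ de Jong}, {\it Families of curves and alterations}, Ann.\ Inst.\ Fourier {\bf 47} (1997), 599--621.

\bibitem{Kis} {\sc C.\ O.\ Kiselman}, {\it Attenuating the singularities of plurisubharmonic functions}, Ann.\ Polon.\ Math.\ {\bf 60} (1994), 173--197.

\bibitem{Kis2} {\sc C.\ O.\ Kiselman}, {\it Ensembles de sous-niveau et images inverses des fonctions plurisousharmoniques}, Bull.\ Sci.\ Math.\ {\bf 124} (2000), 75--92.

\bibitem{Kol} {\sc J.\ Koll\'ar}, {\it Lectures on resolution of singularities}, Ann.\ of Math.\ Stud.\ {\bf 166}, Princeton University Press, 2007.

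\bibitem{Siu} {\sc Y.-T.\ Siu}, {\it Analyticity of sets associated to Lelong numbers and the extension of closed positive currents}, Invent.\ Math.\ {\bf 27} (1974), 53--156.

\bibitem{Tem} {\sc M.\ Temkin}, {\it Stable modification of relative curves}, J.\ Algebraic Geom.\ {\bf 19} (2010), 603--677.

\bibitem{Vig} {\sc G.\ Vigny}, {\it Lelong-Skoda transform for compact K\"ahler manifolds and self-intersection inequalities}, J.\ Geom.\ Anal.\ {\bf 19} (2009), 433--451.

\end{thebibliography}

\end{document}
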